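# Shortest Directed Paths and Cycles of Prescribed Topology in Surface Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a surface $\Sigma$ and a directed graph $H$ drawn on it. Given a directed graph $G$ embedded on $\Sigma$ with non-negative real edge lengths, we compute a shortest subgraph of $G$ that is the image of $H$ under a homeomorphism of $\Sigma$. The images of any vertices of $H$ may be prescribed. The algorithm is deterministic and strongly polynomial.

In particular, on every fixed surface we can find $k$ vertex-disjoint directed paths of minimum total length between given pairs of terminals, for every fixed $k$. We can also find a shortest simple directed cycle that is contractible, separating, or splitting. The degree of the polynomial depends on $\Sigma$ and $H$, and our proof gives no explicit bound on it.

## 1 Introduction

Many optimization problems on surface graphs become much harder when the solution may not repeat a vertex. Shortest non-contractible and non-separating closed walks are automatically simple. Cabello, Colin de Verdière, and Lazarus [4], Erickson [10], and Fox [13] find them efficiently, even in directed graphs.

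For other types of cycle, simplicity is a real constraint. In undirected graphs, Cabello [3] finds a shortest simple contractible cycle in polynomial time and proves that the separating version is NP-hard. Even detecting a simple separating cycle is NP-hard, as is detecting a *splitting* cycle, one that is separating but not contractible [5]. Erickson and Wang [11] show that in directed graphs the shortest simple contractible cycle is NP-hard to find as well. These reductions use surfaces of growing genus. For fixed genus, Chambers et al. [7] find shortest splitting curves, but their graph is undirected and their curves may repeat vertices.

The same constraint defines the *min-sum disjoint paths* problem, which asks for $k$ vertex-disjoint paths of minimum total length joining given pairs of terminals. In undirected graphs, Björklund and Husfeldt [2] solved the case of two pairs and unit lengths, and several planar cases were solved with terminals on few faces [9, 15]. Zhao and Xiao [22] recently solved the undirected problem for every fixed $k$.

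In directed graphs, even feasibility is NP-hard for two pairs [12]. Schrijver [21] decides feasibility for fixed $k$ in planar digraphs, and his method extends to fixed surfaces, but it does not minimize length. Colin de Verdière and Schrijver [8] minimize length in planar digraphs with all sources on one face and all sinks on another. Recent algorithms [1, 6, 18] handle the case in which lengths are positive and each path must itself be a shortest path. We know of no published polynomial-time algorithm for the directed min-sum problem even for two pairs on the torus.

### 1.1 Our results

We solve these problems on every fixed surface, orientable or not. Theorem 7.2 says that a shortest copy of any fixed embedded digraph can be found in polynomial time. The results on disjoint paths and simple cycles are special cases. The surface and the pattern must both be fixed unless P = NP.

The algorithm, given in Section 3, builds a polynomial-size family of walks in a constant number of rounds. Each round cuts the surface along two walks found earlier and computes shortest systems of parallel paths between them in a covering space. We prove that every path of the optimal solution eventually joins the family.

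Suppose some path never does. Section 4 arranges the pieces of the solution that run beside it into a *tube*. Section 5 shows that a tube cannot be closed off on both sides, and Section 6 shows that a wide tube can be shortcut. Section 7 derives a contradiction by considering a widest tube.

Several ingredients come from earlier work. Kutz [17], Erickson [10], and Fox [13] search finite parts of covering spaces. Simple curves are enumerated by counting their pieces in a polygon in [7, 13, 21]. We encode nested regions by minimum cuts as in Picard [20]. Our decomposition of the complement of the solution resembles the corridors of [14], with Voronoi chords as in [19]. Zhao and Xiao [22] also reroute an optimal solution through a grid of cheap connections, in the undirected setting.

## 2 Preliminaries

### 2.1 Patterns and Copies

Let $\Sigma$ be a compact connected surface without boundary. A *pattern* is a directed graph $H$ embedded on $\Sigma$. It may have loops, parallel edges, and isolated vertices, and its faces need not be disks. All constants may depend on $\Sigma$ and $H$.

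The input is a directed graph $G$ embedded on $\Sigma$, with non-negative lengths, together with prescribed images for some vertices of $H$. A *copy* of $H$ is a subgraph $h(H)$ of $G$, where $h$ is a homeomorphism of $\Sigma$ that takes vertices to vertices as prescribed and takes edges to directed paths. The images of the vertices are the *nodes*, and the images of the edges are the *branches*. By trying all placements, we may assume that every node is prescribed.

We can test whether a subgraph is a copy in polynomial time. For each of the $O(1)$ ways to match its branches with the edges of $H$, we cut along both graphs and compare the pieces and their gluings using the classification of surfaces.

### 2.2 Lengths

By subdividing and adding edges, we make the underlying graph of $G$ a simplicial triangulation of $\Sigma$. Let $n$ be its size. Each edge has two *darts*, one in each direction. A dart absent from the input receives a length exceeding the sum of all input lengths. If a shortest copy uses such a dart, the original instance is infeasible.

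We append to the length of each dart a distinct standard basis vector, and we compare lengths $\ell$ lexicographically. All lengths are now positive, and different multisets of darts have different lengths. In particular, the shortest copy is unique.

### 2.3 Cutting

Given disjoint walks $\sigma$ and $\tau$, remove a thin open neighborhood of each, and let $\Omega$ be a component of what remains. Since $\Sigma\setminus\Omega$ has at most two components, $\Omega$ has bounded genus and $O(1)$ boundary cycles. Edges leaving $\sigma\cup\tau$ now end on $\partial\Omega$ at vertices of degree one, called *pins*. Shortened edges keep their lengths, and we identify paths between pins with the corresponding walks in $G$. We write $\tilde\Omega$ for the universal cover of $\Omega$.

## 3 Generating Candidate Paths

### 3.1 Parallel Paths in a Disk

Consider a graph with dart lengths, drawn in a disk $\Delta$ and meeting $\partial\Delta$ only at vertices of degree one. Fix such vertices $a_1,\dots,a_m,b_m,\dots,b_1$ in cyclic order, and give each index $j$ a *sign*. A *bundle* consists of disjoint paths $R_1,\dots,R_m$, where $R_j$ runs from $a_j$ to $b_j$ or from $b_j$ to $a_j$ according to the sign of $j$. Each $R_j$ divides $\Delta$ into a *back* and a *front*, with larger indices in front. When $m=1$, either side may be named the front.

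A *filtration* is a tuple $X=(X_1,\dots,X_m)$ of sets of faces with the following properties.

- **(F1)** A face meeting $\partial\Delta$ behind $a_j$ and $b_j$ is in $X_j$. A face meeting $\partial\Delta$ in front of them is not.
- **(F2)** If $f\in X_j$ and $j<m$, then $f$ and all faces sharing a vertex with $f$ are in $X_{j+1}$.

Let $\partial X_j$ consist of the edges separating $X_j$ from its complement, directed so that $X_j$ lies on the side where the back of $R_j$ would lie. Put $\ell(X)=\sum_j\ell(\partial X_j)$. The backs of the paths in a bundle form a filtration of the same length.

**Lemma 3.1.**

(a) *The sets $\partial X_j$ are pairwise vertex-disjoint, and they contain the paths of a bundle.*

(b) *Filtrations are closed under coordinatewise union and intersection, and $\ell(X\cup Y)+\ell(X\cap Y)\le\ell(X)+\ell(Y)$.*

(c) *Given sets of faces $F^-$ and $F^+$, a shortest filtration with $F^-\subseteq X_1$ and $F^+\cap X_m=\emptyset$ can be computed in strongly polynomial time.*

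**Proof.** The darts of $\partial X_j$ alternately enter and leave each interior vertex. By (F1), they form a unit flow between $a_j$ and $b_j$. By (F2), every face at a vertex of $\partial X_j$ belongs to all later sets. This proves (a).

Each $\ell(\partial X_j)$ is a directed cut function on the dual graph, and all the constraints are implications or fixed memberships. This gives (b). For (c), compute a minimum cut in $m$ copies of the dual graph, with arcs of infinite capacity enforcing the constraints. ∎

### 3.2 Finite Parts of Covering Spaces

The next lemma is a version of the two-face problem [8] in which the paths may run in both directions.

**Lemma 3.2.** *Suppose $\Omega$ is an annulus, with pins $a_1,\dots,a_m$ on one boundary cycle and $b_1,\dots,b_m$ on the other, where $m$ is constant. Shortest disjoint paths joining each $a_j$ to $b_j$ in prescribed directions can be computed in strongly polynomial time.*

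**Proof.** Number the $a_j$ in cyclic order. The cover $\tilde\Omega$ is a strip with a deck translation $\theta$. Any solution lifts to consecutive disjoint paths $R_1,\dots,R_m,\theta R_1$, which together span $O(n)$ periods. Hence there are polynomially many choices for the lifted ends. For each choice, the sides of all but polynomially many faces are known in advance.

Apply the construction of Lemma 3.1(c), imposing (F2) also between $X_m$ and $X_{m+1}=\theta X_1$. All translates of the resulting paths are disjoint, so their projections are disjoint simple paths. Conversely, every solution gives such a filtration. ∎

**Lemma 3.3.** *Given $\Omega$ and a lift $\tilde a$ of a pin $a$, we can compute in polynomial time a disk $\Delta\subseteq\tilde\Omega$ with the following property. If a simple curve starts at $a$, follows $\partial\Omega$, and then follows a path of the graph, its lift from $\tilde a$ lies in $\Delta$.*

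**Proof.** Cut $\Omega$ into a polygon along $O(1)$ disjoint arcs that avoid the vertices and cross each edge $O(1)$ times. Then $\tilde\Omega$ is a tree of copies of this polygon. The copy in which a lifted curve ends is determined by its reduced sequence of crossings with the arcs.

The curves in question, and their prefixes, have at most $N=O(n)$ crossings. It suffices to list polynomially many sequences that include the reduced sequence of every simple curve from $a$ with at most $N$ crossings. The copies visited by the listed sequences form a subtree, and we let $\Delta$ be their union.

Given such a curve, make a small hole at its end. Join the hole to $\partial\Omega$ by one more arc inside the polygon, crossing the curve at most $N+1$ times. Up to homeomorphism, there are $O(1)$ ways to place this arc. Remove all bigons between the curve and the arcs, which does not change the reduced sequence for the original arcs. The curve now consists of disjoint pieces, each joining two different sides of a polygon with $O(1)$ sides. It is therefore determined by the number of pieces joining each pair of sides. We enumerate all $N^{O(1)}$ choices of these numbers. ∎

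An edge crossing $\partial\Delta$ is cut off there by a vertex of degree one, so Lemma 3.1 applies to $\Delta$.

### 3.3 The Candidate Families

Give the $i$th undirected edge of $G$ the auxiliary weight $2^i$, and call shortest paths for these weights *geodesics*. Let $\mathcal F_0$ contain the single vertices and all walks formed by a geodesic, an edge, and another geodesic. Either geodesic may be trivial.

The family $\mathcal F_{t+1}$ contains $\mathcal F_t$ and the results of the following operations. In (2) and (3), we try all disjoint $\sigma,\tau\in\mathcal F_t$, all components $\Omega$, all $m\le t$, and all signs.

1. Reverse a walk of $\mathcal F_t$, take a subwalk of one, or concatenate two.
2. Build a disk $\Delta$ by Lemma 3.3, for any pin. Choose any $2m$ lifted pins on it and either choice of front. Optionally choose lifts $\beta^-$ and $\beta^+$ of walks in $\mathcal F_t$ lying in $\Omega$, and let $F^\pm$ be the faces of $\Delta$ touching $\beta^\pm$. Apply Lemma 3.1(c), extract a bundle, and project its paths to $G$.
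3. If $\Omega$ is an annulus, apply Lemma 3.2 to any choice of pins.

Only polynomially many lifts of a walk meet $\Delta$. By induction, for each constant $t$, the family $\mathcal F_t$ has polynomial total size and can be computed in strongly polynomial time.

Our goal is to prove that, for some constant $t$, every branch of the shortest copy belongs to $\mathcal F_t$.

## 4 Strands and Tubes

### 4.1 A Sequence of Counterexamples

Suppose no such constant exists. Then for every $i$ there is an instance whose shortest copy has a branch outside $\mathcal F_i$. We work with this sequence of instances until Lemma 7.1.

To avoid repeatedly passing to subsequences, fix a non-principal ultrafilter on the indices. Every object below, including $G$ and its shortest copy $P$, is a sequence with one term from each instance. A statement that makes sense in a single instance *holds* if it holds on a set of indices in the ultrafilter. A *constant* does not depend on the index. Each construction below uses a constant number of objects and statements, so it can be carried out in an actual instance. In particular, constructing a copy shorter than $P$ is a contradiction.

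The *rank* of a walk is the least $t$ for which it belongs to $\mathcal F_t$. A walk is *tame* if its rank is at most some constant, and *wild* otherwise. Subwalks of tame walks are tame, as are concatenations of a constant number of tame walks.

A *stretch* is a subpath of a branch of $P$. Two vertices of a stretch are *near* if the subpath between them is tame, and *far* otherwise. By assumption, a wild stretch exists.

### 4.2 Chords and Marks

Join each vertex of $G$ by a geodesic to the closest vertex of $P$. These geodesics form a forest $F$ with one tree for each vertex of $P$. An edge outside $P\cup F$, extended along $F$ at both ends, gives a walk in $\mathcal F_0$ that meets $P$ only at its ends. We call this walk a *chord*. Chords do not cross, and chords with no common end are disjoint.

The duals of the edges outside $P\cup F$ form a graph homotopy equivalent to $\Sigma\setminus P$. This graph has $O(1)$ components and $O(1)$ independent cycles. Cutting $\Sigma$ along $P\cup F$ and $O(1)$ *extra* edges therefore leaves $O(1)$ triangulated polygons without interior vertices.

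Contract the boundary edges that come from $F$, collapsing their triangles. Each corner of the resulting triangulated polygons is a copy of a vertex of $P$, and each diagonal is represented by a chord. A subpolygon with no extra edge on its boundary corresponds to an open disk in $\Sigma\setminus P$, bounded by chords and by $P$.

Let $B_0$ be any set of $O(1)$ vertices of $P$ that includes the nodes and the ends of the extra edges after contraction. A boundary edge of a polygon is *$j$-marked* if it has an end in $B_j$. Any three boundary edges of a polygon are separated from one another by exactly one triangle. We obtain $B_{j+1}$ from $B_j$ by adding the ends of all $j$-marked edges and the corners of all triangles that separate three $j$-marked edges. For constant $j$, the set $B_j$ has constant size.

A vertex is *marked* if it lies in $B_j$ for some constant $j$. A boundary edge is marked if one of its ends is, in which case both are. A stretch is *clean* if it has no marked vertex.

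**Lemma 4.1.** *Every wild stretch contains any constant number of pairwise far vertices, and it contains a clean wild stretch.*

**Proof.** If the stretch has rank $r$, its shortest prefix of rank at least $r/2$ has rank at most $r/2+1$. The remaining suffix then has rank at least $r-1$. Both are wild, and repeated splitting proves the first claim.

For constant $j$, the set $B_j$ cuts the stretch into a constant number of pieces, one of which is wild. In instance $i$, take the largest $j\le i$ for which some substretch has rank at least $j$ and avoids $B_j$. These values of $j$ exceed every constant, so the chosen substretch is clean and wild. ∎

Two unmarked vertices belong to the same *strand* if a clean stretch joins them. A strand is linearly ordered. It has two sides, each running along the boundary of one polygon.

Consider a diagonal with an end on one side of a strand. It is a *rung* if both boundary arcs between its ends contain marked edges. Otherwise it is a *lid*, and it cuts off one side of a clean stretch of that strand.

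**Lemma 4.2.** *Suppose a side of a strand $L$ has a rung.*

(a) *The rungs of that side are linearly ordered, with both ends moving monotonically. Their opposite ends either coincide or lie on a single side of a strand. That side is not the given side of $L$.*

(b) *Every vertex of $L$ either has a rung on the given side, or lies under a lid on that side whose two ends have rungs.*

**Proof.** Take two rungs. The region between them is bounded by a clean stretch of $L$, possibly a single vertex, and by an opposite boundary arc $\alpha$. There is a marked edge beyond each rung. If $\alpha$ also contained a marked edge, the triangle separating the three would lie on the dual path between the rungs. It would then have a marked corner on the clean stretch, which is impossible. So $\alpha$ is a single corner or a side of a clean stretch. It cannot lie on the given side of $L$, since the rungs are not lids. This proves (a).

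Fix a rung $e$ and marked edges $q$ and $r$ on its two sides. By the preceding paragraph, the rungs are exactly the diagonals at this side of $L$ that separate $q$ from $r$. List all diagonals separating $q$ from $r$ in order, preceded by $q$ and followed by $r$. Consecutive members are two edges of a triangle.

A vertex $x$ of $L$ without a rung is cut off by the third edge of one of these triangles. One end of that third edge lies on $L$, between $x$ and $e$, and is unmarked. Hence the triangle does not separate three marked edges. Its third edge is therefore a lid, and its other two edges are rungs. ∎

By (a), rungs between unmarked vertices pair up sides of strands. Each side has at most one partner, and no side is its own partner. The description using $q$ and $r$ also shows that a clean stretch with a rung has a first and a last rung.

### 4.3 Tubes

A clean wild stretch is *capped* on a side if one of the following holds on that side:

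- its ends are joined by a lid; or
- its ends have rungs whose opposite ends coincide or are near.

In either case its ends are joined by a tame walk, its *cap*. The stretch and its cap bound an open disk in $\Sigma\setminus P$.

A clean wild stretch is *open* on a side if it has no wild intersection with a stretch capped on that side. Its wild substretches are then open too.

**Lemma 4.3.** *Suppose $I$ is open on a side. Every vertex of $I$ is near a vertex of $I$ with a rung on that side. Rungs from far vertices of $I$ have far opposite ends.*

**Proof.** We first find one rung. Choose $x\in I$ far from both ends. If a lid with both ends in $I$ passes over $x$, replace $x$ by an end of the maximal such lid. This end is near $x$, because $I$ is open.

Now $x$ has a diagonal leaving this side of $I$. Otherwise its outermost edges in the two directions would span a triangle whose third edge passes over $x$. The diagonal is not a lid, since it would cover a wild part of $I$. So it is a rung.

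Lemma 4.2(b) now applies. The stretch under any lid has tame intersection with $I$. If it meets $I$, one of its ends therefore lies in that intersection. This proves the first claim. The second follows from the definition of a cap. ∎

The *shadow* of $I$ is the stretch between the opposite ends of its first and last rungs. It is clean and wild.

A *tube* is a sequence $I_1,\dots,I_m$ of clean wild stretches, called *lanes*, where $m$ is constant. Each lane has a front and a back side. For $j<m$, lane $I_j$ is open in front, and $I_{j+1}$ is its shadow, with its back facing $I_j$. The tube is *proper* if its lanes lie on distinct strands.

A *transversal* is a walk from $I_1$ to $I_m$ that alternately follows a tame stretch of $I_j$ and crosses a rung to $I_{j+1}$. Transversals are tame. By Lemmas 4.2 and 4.3, one starts at every vertex of $I_1$. Transversals with far starting points keep their order and remain far apart on every lane.

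In a proper tube, two far transversals $\sigma$ and $\tau$ are disjoint paths. They cut from each lane $I_j$ a wild path $S_j$ joining $\sigma$ to $\tau$. The disks between their rungs glue along these paths into a rectangle, which we call a *cell*. Between $\sigma$ and $\tau$, the cell meets $P$ only in the paths $S_j$.

Let $\Omega$ be the component containing the cell after cutting along $\sigma$ and $\tau$. We lift the cell to $\tilde\Omega$ and keep the names $S_j$. Each $S_j$ separates $\tilde\Omega$ into a back and a front, so filtrations make sense in $\tilde\Omega$.

**Lemma 4.4.** *Let $X^*$ be the filtration given by $S_a,\dots,S_b$, where $a\le b$. Optionally, let $\beta^-$ and $\beta^+$ be lifts of tame walks, lying strictly behind $S_a$ and strictly in front of $S_b$, respectively. There is a filtration $X$ such that:*

- *$\ell(X)<\ell(X^*)$;*
- *$X\supseteq X^*$ or $X\subseteq X^*$;*
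- *all faces touching $\beta^-$ are in $X_a$, and no face touching $\beta^+$ is in $X_b$.*

**Proof.** The disk $\Delta$ of Lemma 3.3, built from an end of $S_a$, contains $S_a,\dots,S_b$. In some constant round, operation (2) solves the corresponding constrained problem, for which $X^*$ is feasible.

If $X^*$ were shortest, the computed boundaries would project to exactly the darts of $S_a,\dots,S_b$, by Section 2.2. The operation would output these paths, although they are wild. So some feasible $Y$ is shorter. By Lemma 3.1(b), one of $Y\cup X^*$ and $Y\cap X^*$ is also shorter than $X^*$. Extend it by $X^*$ outside $\Delta$. By (F1), this adds no boundary. ∎

## 5 Capped Tubes

If a tube were capped on both sides, we could confine the improvement from Lemma 4.4 to a disk where nothing obstructs it.

**Lemma 5.1.** *If $I_1,\dots,I_m$ is a proper tube and $I_1$ is capped at the back, then $I_m$ is open in front.*

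**Proof.** Take a counterexample with $m$ minimum. Then $I_m$ has wild intersection with a stretch $C_m$ capped in front. By minimality, we can repeatedly take shadows backward to obtain a tube $C_m,\dots,C_1$. Since sides have unique partners, $C_j$ lies on the strand of $I_j$. We use the front and back of the original tube throughout.

*Common transversals.* Suppose $j>1$ and $I_j\cap C_j$ is wild. This stretch is open at the back, so each of its vertices is near one of its vertices that has a backward rung. Since $I_j$ is the shadow of $I_{j-1}$, the rung can be chosen to end in $I_{j-1}$. It also ends in $C_{j-1}$. Far vertices have far images, so $I_{j-1}\cap C_{j-1}$ is wild. By induction, the two tubes have any constant number of pairwise far common transversals.

*Barriers.* Let $\beta^+$ be the walk that starts at one end of $C_1$, follows the transversal made of first rungs to $C_m$, follows the cap, and returns along last rungs to the other end of $C_1$. This walk is tame.

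For each $j$, the lane $C_j$ and part of $\beta^+$ bound an open disk $Z_j$ in front of $C_j$. It is obtained by gluing the cap's disk to the disks between consecutive lanes $C_j,\dots,C_m$. These disks are disjoint, because they border different sides of strands. We have $Z_1\supseteq\dots\supseteq Z_m$, and $Z_j$ meets $P$ only in $C_{j+1},\dots,C_m$. Define $\beta^-$ in the same way from the other tube.

The walks $\beta^\pm$ meet $P$ in a constant number of tame stretches. Given enough common transversals, we can therefore choose consecutive ones, $\sigma$ and $\tau$, so that they and the paths $S_j$ between them avoid $\beta^\pm$.

Both $\sigma$ and $\tau$ are slits attached to the boundary of $Z_1$, so $Z_1\cap\Omega$ is simply connected. Lift it together with the cell. The lift of $\beta^+$ along its boundary lies strictly in front of $S_m$. Lift $\beta^-$ symmetrically, and apply Lemma 4.4 to all $m$ lanes. By the symmetry between the two tubes, we may assume $X\supseteq X^*$.

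*A shorter copy.* Let $W_j$ be the set of triangles in $Z_j$ whose lifts belong to $X_j$. No triangle of $W_j$ touches the part of the boundary of $Z_1$ formed by $\beta^+$. By (F1), none touches $\sigma$ or $\tau$.

Push $C_j$ forward across $W_j$. The result is a unit flow $\varphi_j$ between the ends of $C_j$. It consists of the darts of $C_j$ with no triangle of $W_j$ in front, together with the boundary darts of $W_j$ inside $Z_j$. Every dart of $\varphi_j$ outside $C_j\setminus S_j$ lifts to a dart of $\partial X_j$. Hence
$$\sum_j\ell(\varphi_j)\le\sum_j\ell(C_j)-\ell(X^*)+\ell(X)<\sum_j\ell(C_j).$$

Suppose $\varphi_j$ and $\varphi_i$ share a vertex $v$, where $j<i$. Since $v\in C_i\cup Z_i$, it is not on $C_j$. So $v$ lies in $Z_j$ and touches $W_j$. By (F2), all triangles at its lift belong to $X_i$. Thus all triangles of $Z_i$ at $v$ belong to $W_i$. Also $v$ is not an end of $C_i$, since those ends lie on $\beta^+$. Therefore $v$ is not on $\varphi_i$, a contradiction.

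The flows are thus disjoint from one another and from the rest of $P$. Choose a path in each, and replace $C_m,\dots,C_1$ by these paths, in this order. Each replacement moves one path within a disk containing nothing else of the current subgraph. The result is a copy shorter than $P$, a contradiction. ∎

## 6 Wide Tubes

We next bound the number of lanes in a proper tube. We first show that a copy needs only a constant number of passages through a rectangle if they can be reconnected freely. We then use Lemma 4.4 to make the reconnection without increasing the length.

### 6.1 Few Lanes Suffice

We use Kruskal's theorem [16] in the following form. In every infinite sequence of finite rooted ordered trees with labels from a finite set, some tree embeds topologically in a later one, preserving order and labels.

**Lemma 6.1.** *There is a constant $K\ge1$ with the following property. Let $D$ be a rectangle that contains no node and meets a copy $P$ in disjoint arcs joining its left and right sides. There are sets $A$ and $A'$ of these arcs, with $|A|=|A'|\le K$ and with the same sequence of directions, such that joining the left ends of $A$ to the right ends of $A'$ in order inside $D$ completes a subgraph of $P\setminus D$ to a copy.*

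**Proof.** The statement is purely topological. A *diagram* consists of $D$, with its four sides named, and a directed graph outside $D$ with labeled nodes and with loose ends on the left and right sides. A diagram is *good* if joining these ends in order gives a homeomorphic image of $H$ with the correct labels. A *bridge* is a component that is a path without nodes and has both ends on $D$. It suffices to bound the number of bridges in good diagrams that are minimal under deletion of bridges.

The boundary of $D$ and the components other than bridges form a topological graph $\Gamma$ of bounded size. Add arcs with ends on $\Gamma$, otherwise disjoint from the diagram, until all faces are disks. Then choose a minimal set of bridges and added arcs whose union with $\Gamma$ still has only disk faces. Call this union the *frame*.

By minimality, each chosen bridge or arc has the same face on both sides. So the frame has as many faces as $\Gamma$, and Euler's formula bounds its size. There are therefore finitely many frames, up to homeomorphisms preserving the labels, the directions, and the role of each edge.

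The remaining bridges are disjoint directed chords in the faces of the frame. Read around each face from a fixed corner. Write a distinct letter for each corner, and write a matched pair of parentheses, labeled by direction, for each bridge. These words encode the diagram as an ordered tree with finitely many possible labels.

Suppose there are minimal good diagrams with strictly increasing numbers of bridges. We may assume that they have the same frame. By Kruskal's theorem, the words of one arise from those of a later one by deleting matched pairs. The earlier diagram is then homeomorphic to the later one with some bridges deleted, contradicting minimality. ∎

### 6.2 Tiles

Put $M_0=3K(2K+1)$, $M=M_0^2$, and $J=2^{M^2}+1$. Suppose a proper tube has $J$ lanes. We refer to the lanes by their numbers. The *sign* of a lane records its direction along the tube.

Consider one lifted cell. An interval $[a,b]$ with $1<a\le b<J$ is a *forward tile* if there are disjoint paths $R_a,\dots,R_b$ in $\tilde\Omega$ with the following properties. Each $R_j$ has the ends and direction of $S_j$ and lies weakly in front of it, and
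$$\sum_{j=a}^{i}\ell(R_j)<\sum_{j=a}^{i}\ell(S_j)\qquad\text{for all }i\in[a,b].\tag{$*$}$$
We call $R_j$ the *route* of lane $j$. *Backward tiles* are defined by reversing the order of the lanes.

**Lemma 6.2.** *Every cell has $M$ forward tiles, or $M$ backward tiles, that partition an interval of lanes.*

**Proof.** Apply Lemma 4.4 to $[a,b]$, where $1<a\le b<J$. If $X\supseteq X^*$, we obtain a shorter bundle with each $R_j$ weakly in front of $S_j$. Take the largest $a'\in[a,b]$ with $\sum_{j=a'}^b(\ell(R_j)-\ell(S_j))<0$. All later suffix sums are non-negative, so $[a',b]$ satisfies $(*)$. The other case is symmetric. Thus $[a,b]$ contains a forward tile ending at $b$ or a backward tile starting at $a$.

For $1\le c<J$, let $f(c)$ be the largest number of consecutive forward tiles ending at lane $c$. Let $g(c)$ be the largest number of consecutive backward tiles starting at lane $c+1$. If the lemma fails, the pair $(f,g)$ takes at most $M^2$ values.

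Start with $[1,J-1]$, and pass to a half whenever that half takes fewer values. We stop at an interval whose two halves take the same values. Choose $c$ in its first half minimizing $g$, and $c'$ in its second half minimizing $f$.

A forward tile $[a,c']\subseteq[c+1,c']$ would give $f(c')>f(a-1)$. A backward tile $[c+1,b]\subseteq[c+1,c']$ would give $g(c)>g(b)$. Both are impossible, contradicting the first paragraph. ∎

For a lane $i$ in a forward tile $[a,b]$, let $\rho(i)$ be the largest lane met by $R_i$. We have $\rho(i)>i$. Otherwise $R_a,\dots,R_i$ would lie in the cell strictly behind $S_{i+1}$, and $(*)$ would give a shorter copy. Since the routes are disjoint and ordered, $\rho$ is non-decreasing within a tile.

By Lemma 4.1, we can divide the tube into any constant number of cells. By the pigeonhole principle, we can *select* $2KJ+1$ cells with the same $M$ tiles and the same function $\rho$. After reversing the lane order if necessary, these tiles are forward.

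Split the tiles into $M_0$ consecutive groups of $M_0$ tiles. If all lanes of some group have the same sign, call the tiles of that group *blocks*. Otherwise call the groups themselves blocks. The union of the blocks is the *window*. In both cases there are $M_0$ blocks, and each contains every sign that occurs in the window.

### 6.3 Changing Lanes

**Lemma 6.3.** *Let $A$ be a set of window lanes, let $i\in A$, and let $q>i$ be a window lane of the same sign with $A\cap(i,q]=\emptyset$. Let $i_1<\dots<i_r$ be the members of $A$ that precede $i$ in its tile. Suppose there are lanes $i<q_1<\dots<q_r<q$ with the same signs as $i_1,\dots,i_r$.*

*Then any part of the window containing $J$ selected cells has disjoint directed paths joining the lanes $A$, at either chosen end, in order to the lanes $(A\setminus\{i\})\cup\{q\}$ at the other end. Their total length is at most that of the window lanes in this part.*

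**Proof.** We describe each path starting from the end with lanes $A$, regardless of its direction. Paths follow their lanes except where stated otherwise. In each exceptional cell, we use only the routes of one prefix of a tile, together with window lanes outside that prefix. The length bound then follows from $(*)$. Every piece we use lies inside the lifted cell, which projects injectively to $\Sigma$.

*Case 1: $\rho(i)\ge q$.* We use one selected cell. The moving path follows $R_i$ until it first meets lane $q$, and then follows lane $q$.

For each $u\le r$, intersect the back of $R_{i_u}$ with the back of $S_{q_u}$. These intersections satisfy (F2). As in Lemma 3.1, their boundaries contain disjoint paths $R'_u$ with the ends of $S_{i_u}$. Since the signs agree, $R'_u$ uses only darts of $R_{i_u}$ and $S_{q_u}$. It lies weakly behind both and weakly in front of $S_{i_u}$. So it avoids $R_i$, lane $q$, and all members of $A$ in earlier tiles or beyond $q$. We use $R'_u$ in place of $S_{i_u}$.

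*Case 2: $\rho(i)<q$.* Put $j_0=i$ and $j_{t+1}=\min\{\rho(j_t),q\}$, stopping at $j_T=q$. Choose distinct selected cells $Q_0,\dots,Q_{T-1}$ so that, for $t\ge1$, cell $Q_t$ comes after $Q_{t-1}$ exactly when $j_t$ has the sign of $i$. This is possible because every pattern of ascents and descents occurs in some permutation.

The moving path follows lane $j_0$ to $Q_0$, follows lane $j_t$ from $Q_{t-1}$ to $Q_t$, and finally follows lane $q$ to the other end. The order of the cells makes these pieces consistently directed. Inside $Q_t$, the path follows $R_{j_t}$ and then turns onto lane $j_{t+1}$.

- For $t\ge1$, it turns at the first point of $R_{j_t}$ on lane $j_{t+1}$.
- For $t=0$, it turns at the point of $R_{j_0}\cap S_{j_1}$ closest along $S_{j_1}$ to the side through which it will leave the cell. The remaining part of $S_{j_1}$ lies strictly in front of $R_{j_0}$.

In either case it meets no lane beyond $j_{t+1}$ during this passage.

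Some lanes preceding $j_t$ in its tile may also be in use in $Q_t$. They are members of $A$ preceding $i$, or earlier lanes $j_s$ of the moving path. Replace each of them by its route. These routes are disjoint, lie strictly behind $R_{j_t}$, and avoid the lanes of earlier tiles.

If $t=0$, monotonicity of $\rho$ shows that they meet no lane beyond $j_1$. They avoid the used part of lane $j_1$ by our choice of turning point. If $t\ge1$, they meet no lane beyond $j_t$, because $\rho(j_s)=j_{s+1}\le j_t$ and $\rho(i_u)\le\rho(i)=j_1$. So all the paths are simple and pairwise disjoint. ∎

**Lemma 6.4.** *Every proper tube has fewer than $J$ lanes.*

**Proof.** Otherwise, construct the window above. Apply Lemma 6.1 to a slight thickening of the rectangle it occupies, obtaining sets $A$ and $A'$. Some $3K$ consecutive blocks avoid $A\cup A'$. For $u\le|A|$, choose a lane $z_u$ in the $(K+u)$th of these blocks with the sign of the $u$th member of $A$.

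We move the members of $A$ to the lanes $z_u$, one at a time. First move those preceding the $3K$ blocks, in decreasing order. Lemma 6.3 applies, with the first $K$ of these blocks supplying $q_1,\dots,q_r$.

Then move those following the $3K$ blocks, in increasing order. Each such move is Lemma 6.3 applied from the other end, starting at lane $z_u$. Here $r=0$, because no other occupied lane lies in the block of $z_u$.

Do the same for $A'$ from the other end of the window. We have joined $A$ to $A'$ using at most $2KJ$ selected cells. No part is longer than the lanes it replaces. In the remaining selected cell, some window lane is unused, so the total length strictly decreases. Lemma 6.1 now gives a copy shorter than $P$. ∎

## 7 Computing Shortest Copies

**Lemma 7.1.** *There is a constant $t$ such that, in every instance, all branches of the shortest copy belong to $\mathcal F_t$.*

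**Proof.** Otherwise, consider the sequence of counterexamples from Section 4. Over all choices of $B_0$, take a proper tube $I_1,\dots,I_m$ with as many lanes as possible. Such a tube exists by Lemmas 4.1 and 6.4.

We may assume $I_m$ is open in front. If it is not, its strand has a stretch capped in front. By Lemma 5.1, the backward tube from that stretch extends through all $m$ strands and has an open last lane, so we use that tube instead.

Let $I_{m+1}$ be the shadow of $I_m$. By maximality, it lies on one of the $m$ strands. The only side available as a partner for the front of $I_m$ is the back of $I_1$, so it lies on the strand of $I_1$. For $x\in I_1$, let $h(x)$ be the end of a transversal from $x$ to $I_{m+1}$. On far vertices, $h$ either preserves or reverses the order of the strand.

*Case 1: there are far vertices $x,y\in I_1$ with $h(x)$ near $x$ and $h(y)$ near $y$.* Close their transversals along the strand, obtaining disjoint tame closed walks $\sigma$ and $\tau$. The disks between their rungs glue cyclically into an annulus $\Omega$. The copy $P$ meets $\Omega$ in $m$ wild paths joining its two boundary cycles.

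Any other system of disjoint paths in $\Omega$ with the same ends and directions differs from this one by a homeomorphism fixing $\partial\Omega$, and so also gives a copy. Hence the paths of $P$ form the unique shortest such system. Operation (3) outputs them in a constant round, contradicting their wildness.

*Case 2: there are no such vertices.* Then some $x\in I_1$ is far from both ends of $I_1$ and far from $h(x)$. Order the strand so that $h(x)$ follows $x$. If $h$ preserves order, choose a wild stretch $D\subseteq I_1$ between $x$ and $h(x)$ and far from both. If $h$ reverses order, choose $D$ before $x$ and far from it. In both cases the $m$th shadow of $D$ lies after $h(x)$, so it is disjoint from $D$.

Add the ends of $D$ to $B_0$. Choose a wild stretch $D_1\subseteq D$ that is clean for the new marks, and let $D_2,\dots,D_{m+1}$ be its successive shadows for the old marks. We claim that they form a tube for the new marks.

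Old rungs remain rungs, and new lids are old lids. Suppose $D_j$ is clean for the new marks. It has old rungs with distinct opposite ends in $D_{j+1}$. By Lemma 4.2(a), $D_{j+1}$ is clean for the new marks, and all rungs from this side of the new strand of $D_j$ end on the back of the strand of $D_{j+1}$. In particular, none of them is an old lid. So no new cap appears on this side, and $D_j$ remains open with the same shadow. The claim follows by induction.

The stretches $D_1,\dots,D_m$ lie on distinct old strands. The stretch $D_{m+1}$ lies on the old strand of $D_1$, but a marked end of $D$ separates the two. We have a proper tube with $m+1$ lanes, a contradiction. ∎

The algorithm computes $\mathcal F_t$ for this constant $t$. It tries every assignment of a walk in $\mathcal F_t$ to each edge of $H$, and it returns the shortest assignment that forms a copy.

**Theorem 7.2.** *For every fixed surface $\Sigma$ and pattern $H$, there is a deterministic, strongly polynomial algorithm that, given a directed graph embedded on $\Sigma$ with non-negative real lengths and prescribed images for any vertices of $H$, finds a shortest copy of $H$ or reports that none exists.*

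**Corollary 7.3.** *For every fixed surface and every fixed $k$, the min-sum $k$ vertex-disjoint paths problem in directed graphs embedded on that surface can be solved in strongly polynomial time.*

**Proof.** Let $H$ consist of $k$ disjoint edges, with their ends prescribed to be the terminals. Every system of disjoint paths joining the terminal pairs is a copy of $H$. ∎

**Corollary 7.4.** *In a directed graph embedded on a fixed surface, a shortest simple directed cycle that is contractible, separating, or splitting can be computed in strongly polynomial time.*

**Proof.** Up to homeomorphism, a fixed surface has finitely many directed simple closed curves, and each of the three properties is invariant under homeomorphism. Apply Theorem 7.2 to a one-loop pattern for each type with the required property. ∎

## 8 Conclusions and Future Work

We have shown that a shortest directed subgraph of any fixed topological type on any fixed surface can be computed in polynomial time.

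Our proof of Lemma 7.1 relies on Kruskal's theorem and on a limiting argument. It establishes that the constant $t$ exists but supplies no value for it, so the algorithm is not practical as it stands. An explicit bound on the exponent is the first question left open. We also do not know whether shortest simple contractible or separating directed cycles can be found in $f(g)\,n^{O(1)}$ time on surfaces of genus $g$.
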